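# Validity of the steady Prandtl expansion on every interval before separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We justify Prandtl's expansion for the steady planar Navier–Stokes equations with no-slip walls on any interval on which the boundary layer remains attached. The length and the pressure gradient are arbitrary, the walls may be curved, and the layer need not be concave or monotone. The main step is a Gårding inequality, uniform in the viscosity, which shows that any obstruction to linear stability solves a linearized Euler problem.

## 1. Introduction

### 1.1 Setting

We consider

$$\mathbf u\cdot\nabla\mathbf u+\nabla p=\nu\Delta\mathbf u,\qquad \operatorname{div}\mathbf u=0 \tag{1.1}$$

in $\Omega=\{0<x<L,\ h_0(x)<y<h_1(x)\}$, with $L>0$ arbitrary. Put $\delta=\sqrt\nu$ and $\nabla^\perp=(\partial_y,-\partial_x)$, and let $\Gamma$ be the open inlet segment $\{x=0\}$. We allow two geometries.

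- *Channel:* $h_0<h_1$ are smooth on $[0,L]$. The lower curve is a no-slip wall. The upper curve is either a wall or an artificial boundary carrying no layer.
- *Half-strip:* $h_0=0$ and $h_1=\infty$, with a wall at $y=0$.

We write $f\in\mathcal S$ if $f$ is smooth up to the boundary and every derivative, including $f$ itself, decays faster than any power of the unbounded variable (if there is one).

**(E)** The outer flow $\mathbf u_e=(u_e,v_e)=\nabla^\perp\psi_0$ is a steady Euler flow, smooth on $\overline\Omega$ and tangent to the curves $y=h_i$, with $u_e>0$ on $\overline\Omega$. In the half-strip, $\mathbf u_e-(u_\infty,0)\in\mathcal S$ for some $u_\infty>0$.

For a wall $y=h(x)$ set

$$\gamma=\sqrt{1+h'^2},\qquad \mathbf t=\frac{(1,h')}{\gamma},\qquad s=\int_0^x\gamma,\qquad n=\frac{|y-h(x)|}{\gamma},$$

and let $q(s)$ be the value of $|\mathbf u_e|$ on the wall. The Prandtl system for $(u,v)(s,Y)$ is

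$$uu_s+vu_Y-u_{YY}=qq',\quad u_s+v_Y=0,\quad u=v=0\text{ at }Y=0,\quad u\to q\text{ as }Y\to\infty. \tag{1.2}$$

**(P)** Along each wall, endpoints included, we are given an *attached* solution of (1.2). This means that $u-q\in\mathcal S$, $u>0$ for $Y>0$, and $u_Y(s,0)>0$.

### 1.2 Previous results

Guo and Nguyen [GN] justified the expansion over a short moving plate. For a motionless, impermeable wall, the best results I know are the following.

- **Short intervals.** Guo and Iyer [GI1] treat shear outer flows and a class of layers containing the Blasius profile. Gao and Zhang [GZ1, GZ2] treat general attached layers and non-shear outer flows in the half-strip. These results need $L\ll1$, as does the recent axisymmetric result [GLMZ].
- **Long intervals.** Gao and Zhang [GZ1] allow any $L$ if the outer flow is a shear flow, or close to one, and the layer is monotone and concave. Iyer and Masmoudi [IM] reach $L=\infty$ near the Blasius flow. Gao and Xin [GX] treat accelerating flow in an infinite convergent channel.
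- **Forced periodic shear layers.** These are treated for small period in [GM], and under a spectral condition in [CWZ].

At the wall, (1.2) gives $u_{YY}=-qq'$. So a layer in an adverse pressure gradient ($q'<0$) is never concave, and in that regime validity was known only for small $L$. This is the regime in which Prandtl solutions separate [DM, SWZ, DGIM]. We answer the remaining question of whether a Prandtl solution describes Navier–Stokes flows for as long as it stays attached.

### 1.3 Results

Fix an integer $M\ge6$. Let $\mathbf U$ be the Euler–Prandtl expansion of order $M$, constructed in Section 6. It vanishes on the walls.

**Theorem 1.** *Assume (E) and (P). There are constants $C,\nu_0>0$ and a finite-dimensional space $E\subset C_c^\infty(\Gamma)$, all independent of $\nu$, with the following property. For $\nu\le\nu_0$, (1.1) has a solution $\mathbf u^\nu\in\mathbf U+H^1(\Omega)$ with*

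$$\mathbf u^\nu=\mathbf U\ \text{ on }\partial\Omega\setminus\Gamma,\qquad \mathbf u^\nu=\mathbf U+(0,g^\nu)\ \text{ on }\Gamma,$$

*where $g^\nu\in E$, $\|g^\nu\|_{L^\infty}\le C\delta^{M-1}$, and $\|\mathbf u^\nu-\mathbf U\|_{L^\infty}\le C\delta^{M-4}$. In particular, $\mathbf u^\nu=0$ on the walls and*

$$\Big\|\mathbf u^\nu-\mathbf u_e-\sum_{\rm walls}\big(u(s,n/\sqrt\nu)-q(s)\big)\mathbf t\Big\|_{L^\infty(\Omega)}\le C\sqrt\nu. \tag{1.3}$$

*On each wall, with inner unit normal $\mathbf n$, and locally uniformly in $0<x<L$,*

$$\sqrt\nu\,\partial_{\mathbf n}\mathbf u^\nu\cdot\mathbf t=u_Y(s,0)+O(\sqrt\nu). \tag{1.4}$$

The correction $g^\nu$ can only be forced by an inviscid obstruction. Let $\mathcal T$ be the space of functions in $C^\infty(\overline\Omega)$ that have bounded support and vanish on $\partial\Omega$. Put

$$\mu=\frac{\Delta u_e}{u_e},\qquad B_0(\varphi,\zeta)=\int_\Omega(\Delta\varphi-\mu\varphi)\,\mathbf u_e\cdot\nabla\zeta .$$

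Call $\mathbf u_e$ *nondegenerate* if $\zeta=0$ is the only $\zeta\in H^1_0(\Omega)$ such that $B_0(\varphi,\zeta)=0$ for all $\varphi\in\mathcal T$ with $\varphi_x|_\Gamma=0$. This is uniqueness for the adjoint linearized Euler problem. It involves neither $\nu$ nor the layer.

**Theorem 2.** *One can take $E=\{0\}$ in each of the following cases.*

*(a) The flow $\mathbf u_e$ is nondegenerate. Every shear flow satisfying (E) is nondegenerate, for every $L$.*

*(b) The flow $\mathbf u_e$ is any flow satisfying (E), and $\Omega$ is replaced by $\Omega_H=\{0<x<L,\ 0<y-h_0(x)<H\}$. Here $H\le H_0$ is fixed, and $H_0>0$ is independent of $\nu$.*

*In these cases the linearization of (1.1) at $\mathbf U$, with force $\mathbf F\in L^2$, has a unique solution $\mathbf w\in H_0^1$, and*

$$\|\mathbf w\|_{L^2}+\sqrt\nu\,\|\nabla\mathbf w\|_{L^2}\le C\|\mathbf F\|_{L^2}. \tag{1.5}$$

*Moreover, $\mathbf u^\nu$ is the only solution with its boundary values such that $\|\mathbf u^\nu-\mathbf U\|_{L^2}+\sqrt\nu\|\nabla(\mathbf u^\nu-\mathbf U)\|_{L^2}\le c\nu$.*

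An *Oleinik solution* on $[0,s_*)$ is a classical solution of (1.2) such that, on each set $[0,s_1]\times[0,\infty)$ with $s_1<s_*$, the function $u$ is continuous, $u,u_Y,u_{YY}$ are bounded, and $u\ge c\min(Y,1)$. Oleinik's existence theorem [OS, Theorem 2.1.1] produces such solutions.

**Corollary 3.** *Let $\mathbf u_e$ be a smooth Euler flow near a wall $y=h_0(x)$, $0\le x<x_*$, equal to $q\mathbf t$ on the wall with $q>0$. Let $u$ be an Oleinik solution along this wall, with $u(0,Y)-q(0)=O(Y^{-m})$ for all $m$. For every $[a,b]\subset(0,x_*)$ there is $H>0$ such that the conclusions of Theorems 1 and 2 hold, with $E=\{0\}$, in $\{a<x<b,\ 0<y-h_0<H\}$.*

For example, take a flat wall and the potential flow $u_e-iv_e=\sqrt{2(x_0-x-iy)}$. Shen, Wang and Zhang [SWZ] show that increasing data of small slope separate: $u_Y(x,0)\to0$ as $x\to x_*<x_0$. Such data may be taken constant for large $Y$. By (1.4), this wall shear is a limit of rescaled Navier–Stokes wall shears on intervals reaching arbitrarily close to $x_*$.

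**Scope.** As in [GZ1, GZ2], the boundary data away from the walls come from the expansion. Uniqueness is local. Nothing is claimed at or beyond the separation point. I do not know whether degenerate Euler flows exist; Theorems 1 and 2(b) do not depend on this.

### 1.4 Method

The starting point is the coercivity argument of Iyer and Zhou [IZ] for the Rayleigh operator of a flow that vanishes at the wall. They split the domain into a thin wall zone, handled by Hardy's inequality, and its complement, where the flow is bounded below. The second zone costs a large constant, which they absorb by taking $L$ small. The boundary-layer form of this splitting (Lemma 6) and the division by the background velocity come from [GN, GI1, GZ1].

We absorb the large constant with a steep exponential weight whose gradient is parallel to $\mathbf u_e$. The weight destroys coercivity, but only through a zeroth-order term. That term is compact and cannot concentrate in the layer. It therefore survives the limit $\nu\to0$ only as a solution of an inviscid problem, where Rayleigh positivity applies a second time. Compactness arguments appear in other steady layer problems in [GI3, JT].

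## 2. Notation and the approximate solution

Throughout, $\nu$ is small, constants are independent of $\nu$, $\|\cdot\|$ is the $L^2(\Omega)$ norm, and repeated indices are summed. We fix a cutoff $0\le\chi\le1$ equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$.

Let $d$ be the minimum of $1$ and the vertical distance to the walls. We use Poincaré's inequality $\|f\|\le L\|f_x\|$ on $H^1_0$, and Hardy's inequality $\|f/d\|\le C\|f\|_{H^1}$ for $f$ vanishing on the walls.

Since $\Omega$ is simply connected, $\nabla^\perp\psi$ solves (1.1) for some pressure exactly when

$$\mathcal N(\psi):=\nu\Delta^2\psi-\nabla^\perp\psi\cdot\nabla\Delta\psi=0.$$

The Euler equation $\mathbf u_e\cdot\nabla\Delta\psi_0=0$ says that $\Delta\mathbf u_e$ is parallel to $\mathbf u_e$. Hence $\Delta\mathbf u_e=\mu\mathbf u_e$, and taking the divergence gives $\mathbf u_e\cdot\nabla\mu=0$. Rayleigh positivity takes the form

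$$\int|\nabla\varphi|^2+\mu\varphi^2=\int u_e^2\,|\nabla(\varphi/u_e)|^2\ge c\|\varphi\|_{H^1}^2,\qquad\varphi\in H^1_0(\Omega). \tag{2.1}$$

The following is proved in Section 6.

**Proposition 4.** *There is $\Psi\in\psi_0+\mathcal S$, depending on $\delta$, such that $\mathbf U=(U,V)=\nabla^\perp\Psi$ has these properties.*

- **(A1)** *$\mathbf U=0$ on the walls, $\|\mathcal N(\Psi)\|\le C\delta^M$, and (1.3), (1.4) hold with $\mathbf U$ in place of $\mathbf u^\nu$.*
- **(A2)** *$U\ge c\,d/(d+\delta)$, and $|\nabla^k\mathbf U|\le C_k(d+\delta)^{-k}$ for $k\ge0$.*
- **(A3)** *The field $\mathbf b=\mathbf U/U$ satisfies $|\mathbf b|+|\nabla\mathbf b|+d|\nabla^2\mathbf b|\le C$, and $\mathbf b\to\mathbf b_e:=\mathbf u_e/u_e$ uniformly.*
- **(A4)** *$\mathbf U\to\mathbf u_e$ with all derivatives, uniformly on $\{d\ge\eta\}$ for each $\eta>0$. In the half-strip, $\mathbf U-(u_\infty,0)$ is bounded in $\mathcal S$ on $\{y\ge1\}$.*

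The linearization of $\mathcal N$ at $\Psi$ is

$$\mathcal L\varphi=\nu\Delta^2\varphi-\mathbf U\cdot\nabla\Delta\varphi+\Delta\mathbf U\cdot\nabla\varphi .$$

For $\varphi\in H^2$ and $\zeta\in C_c^\infty(\Omega)$, the form $B(\varphi,\zeta)=\langle\mathcal L\varphi,\zeta\rangle$ equals

$$\begin{aligned}B(\varphi,\zeta)&=\nu\int\nabla^2\varphi:\nabla^2\zeta-\int(U_i\partial_j\varphi-\varphi\,\partial_jU_i)\,\partial_i\partial_j\zeta\\&=\nu\int\nabla^2\varphi:\nabla^2\zeta+\int(\mathbf U\Delta\varphi-\varphi\Delta\mathbf U)\cdot\nabla\zeta,\end{aligned} \tag{2.2}$$

where $U_i$ are the components of $\mathbf U$. We use the norms

$$\|\varphi\|_\nu^2=\|\nabla\varphi\|^2+\nu\|\nabla^2\varphi\|^2,\qquad\|\zeta\|_X^2=\|\nabla\zeta\|^2+\nu\|\sqrt U\,\nabla^2\zeta\|^2 .$$

## 3. A uniform Gårding inequality

**Lemma 5.** *Write $\mathbf U=\rho\,\mathbf b$ with any smooth $\rho>0$ in $\Omega$. Let $W$ be smooth, and set $\sigma=\rho W$ and $T_{ij}=\rho^2(b_i\partial_jW-W\partial_jb_i)$. For $\zeta\in C_c^\infty(\Omega)$,*

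$$B(\sigma\zeta,\zeta)=\nu\int\sigma|\nabla^2\zeta|^2+\int\rho^2\Big[\tfrac12(\mathbf b\cdot\nabla W)|\nabla\zeta|^2+(\mathbf b\cdot\nabla\zeta)(\nabla W\cdot\nabla\zeta)\Big]+\mathcal R, \tag{3.1}$$

*where*

$$\begin{aligned}\mathcal R={}&-\int\rho^2W\Big[\tfrac12(\operatorname{div}\mathbf b)|\nabla\zeta|^2+\partial_jb_i\,\partial_i\zeta\,\partial_j\zeta\Big]+\int\zeta\,\partial_iT_{ij}\,\partial_j\zeta\\&-\nu\int\Big[\Delta\sigma|\nabla\zeta|^2+\partial_i\partial_j\sigma\,\partial_i\zeta\,\partial_j\zeta+\zeta\,\nabla\Delta\sigma\cdot\nabla\zeta\Big].\end{aligned}$$

*Moreover,*

$$\partial_iT_{ij}=\rho^2\big[\mathbf b\cdot\nabla\partial_jW-(\operatorname{div}\mathbf b)\partial_jW-\nabla W\cdot\partial_j\mathbf b\big]-W\partial_i(\rho^2\partial_jb_i). \tag{3.2}$$

*Proof.* From $\operatorname{div}(\rho\mathbf b)=0$ we get $\operatorname{div}(\rho^2\mathbf b)=-\rho^2\operatorname{div}\mathbf b$, which gives (3.2). For $\varphi=\sigma\zeta$ the derivatives of $\rho$ cancel:

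$$U_i\partial_j\varphi-\varphi\,\partial_jU_i=\rho^2Wb_i\partial_j\zeta+\zeta T_{ij}.$$

After integration by parts in $x_i$, the convective term in (2.2) is therefore

$$\tfrac12\int\operatorname{div}(\rho^2W\mathbf b)|\nabla\zeta|^2+\int T_{ij}\partial_i\zeta\,\partial_j\zeta+\int\zeta\,\partial_iT_{ij}\,\partial_j\zeta.$$

For the viscous term, expand

$$\nabla^2(\sigma\zeta):\nabla^2\zeta=\sigma|\nabla^2\zeta|^2+\nabla\sigma\cdot\nabla|\nabla\zeta|^2+\zeta\,\nabla^2\sigma:\nabla^2\zeta$$

and integrate the last two terms by parts once. ∎

**Lemma 6 (splitting).** *For $0<\eta<1$ and $f\in C_c^\infty(\Omega)$,*

$$\|f\|^2\le C\eta\nu\int U|\nabla f|^2+C\eta^{-2}\int U^2f^2.$$

*Proof.* Put $f_1=\chi(d/(\eta\delta))f$. Near each wall, integration by parts along vertical lines gives $\int f_1^2=-2\int d\,f_1\partial_df_1$. Hence $\|f_1\|\le2\|d\,\partial_yf_1\|$, and so

$$\|f\|^2\le C\int_{d\le2\eta\delta}d^2f_y^2+C\int_{d\ge\eta\delta}f^2.$$

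By (A2), $d^2\le C\eta\nu U$ on the first set and $U\ge c\eta$ on the second. ∎

**Proposition 7.** *There is a smooth weight $W$, independent of $\nu$, such that for all $\zeta\in C_c^\infty(\Omega)$,*

$$\|\zeta\|_X^2\le C\big(B(UW\zeta,\zeta)+C\|\zeta\|^2\big),\qquad\|UW\zeta\|_\nu\le C\|\zeta\|_X. \tag{3.3}$$

*Proof.* Extend $m=v_e/u_e$ to a Schwartz function on $\mathbb R^2$. Solve $\tau_y=m\tau_x$ with $\tau(x,0)=x$ along the characteristics $dx/dy=-m$. These exist globally, and the derivative of their flow, $\exp(-\int m_x\,dy)$, is bounded above and below. Thus

$$\nabla\tau=\tau_x\mathbf b_e,\qquad\tau_x\ge c,$$

and $\tau$ and all its derivatives are bounded on $\Omega$. Add a constant so that $\tau\ge0$ on $\Omega$.

Apply Lemma 5 with $\rho=U$ and $W=e^{K\tau}\ge1$. Until $K$ is fixed, only constants written $C_K$ depend on $K$, and $\nu$ is small depending on $K$. Put

$$J=\int W|\nabla\zeta|^2,\qquad J_1=\int U^2W|\nabla\zeta|^2,\qquad J_2=\nu\int UW|\nabla^2\zeta|^2.$$

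We have $\nabla W=KW\tau_x\mathbf b_e$, $|\mathbf b_e|\ge1$, and $\mathbf b\to\mathbf b_e$ uniformly. So the second term of (3.1) is at least $cKJ_1$.

By (A2), (A3) and (3.2),

$$\nu|\nabla^2\sigma|\le CW+C_K\delta,\qquad\nu|\nabla^3\sigma|+|\partial_iT_{ij}|\le CW/d+C_K.$$

Hardy's inequality gives $\|\sqrt W\zeta/d\|^2\le CJ+C_K\|\zeta\|^2$. Also $C_K\|\zeta\|\|\nabla\zeta\|\le J+C_K'\|\zeta\|^2$. Hence $|\mathcal R|\le C_1J+C_K\|\zeta\|^2$, with $C_1$ independent of $K$, and

$$B(UW\zeta,\zeta)\ge J_2+cKJ_1-C_1J-C_K\|\zeta\|^2.$$

Lemma 6, applied to $\sqrt W\partial_j\zeta$, gives $J\le C\eta J_2+C_K\nu J+C\eta^{-2}J_1$. Absorb the middle term, and choose $\eta$ independently of $K$ so that

$$(C_1+1)J\le\tfrac12J_2+C_2J_1 .$$

Now fix $K=C_2/c$. Then $B(UW\zeta,\zeta)\ge J+\frac12J_2-C_K\|\zeta\|^2$, which is the first inequality.

The second follows from $U+\delta|\nabla U|\le C$, from $|\nabla U|+\delta|\nabla^2U|\le C/d$, and from Hardy's inequality. ∎

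## 4. Removing the compact term

Let $\hat y=(y-h_0)/(h_1-h_0)$ in the channel and $\hat y=y$ in the half-strip. Regard $g\in C_c^\infty(\Gamma)$ as a function of $\hat y$, and set

$$\Lambda g=x(1-x/L)^2g(\hat y).$$

Then $\Lambda g\in\mathcal T$, $\partial_x\Lambda g=g$ on $\Gamma$, and $\nabla\Lambda g=0$ on the rest of $\partial\Omega$. For a finite-dimensional $E\subset C_c^\infty(\Gamma)$ define

$$\mathcal V_E=H_0^2(\Omega)\oplus\Lambda E,\qquad N_E(\zeta)=\sup\{B(\varphi,\zeta):\varphi\in\mathcal V_E,\ \|\varphi\|_\nu\le1\}.$$

**Proposition 8.** *There is a finite-dimensional $E$, independent of $\nu$, such that for small $\nu$,*

$$\|\zeta\|_X\le CN_E(\zeta)\qquad\text{for all }\zeta\in C_c^\infty(\Omega). \tag{4.1}$$

*If $\mathbf u_e$ is nondegenerate, or if $\Omega$ is replaced by $\Omega_H$ with $H$ small, one can take $E=\{0\}$.*

*Proof.* By (3.3), with $C$ independent of $E$,

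$$\|\zeta\|_X\le C\big(N_E(\zeta)+\|\zeta\|\big). \tag{4.2}$$

This holds with the same constant on $\Omega_H$, since $UW\zeta$ has the same support as $\zeta$. There $\|\zeta\|\le H\|\zeta_y\|$, which proves the claim for $\Omega_H$.

In the nondegenerate case put $E_k=\{0\}$. In the general case put $E_k=\operatorname{span}(g_1,\dots,g_k)$, where $(g_j)$ is dense in $C_c^\infty(\Gamma)$ for the $H^2$ norm. If the proposition fails, there are $\nu_k\to0$ and $\zeta_k\in C_c^\infty(\Omega)$ with

$$\|\zeta_k\|_X=1,\qquad N_{E_k}(\zeta_k)\to0.$$

Along a subsequence, $\zeta_k\rightharpoonup\zeta$ in $H^1_0$.

**Step 1: $\zeta\ne0$.** By (4.2), it suffices to show that $\zeta_k\to\zeta$ in $L^2$. In the channel this is Rellich's theorem.

In the half-strip we also need a tail bound. Apply Lemma 5 with $\rho=1$, $\mathbf b=\mathbf U$, and the weight $W_R=(1+x)\omega$, where $\omega=1-\chi(y/R)$. On its support, $\mathbf U=(u_\infty,0)+O(1/R)$ and $\nabla W_R=(\omega,0)+O(1/R)$. All derivatives of these two fields are $O(1/R)$. Hence

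$$\frac{u_\infty}2\int\omega|\nabla\zeta_k|^2\le B(W_R\zeta_k,\zeta_k)+\frac CR\le CN_{E_k}(\zeta_k)+\frac CR.$$

Poincaré's inequality in $x$ gives $\limsup_k\|\zeta_k\|^2_{L^2(y>2R)}\le C/R$, as needed.

**Step 2: the limit equation.** Let $\varphi\in\mathcal T$ vanish near the curves $y=h_i$, with $\varphi_x|_\Gamma\in\bigcup_kE_k$. We claim that $B_0(\varphi,\zeta)=0$.

By (2.2) and (A4), $B(\varphi,\zeta_k)\to B_0(\varphi,\zeta)$. Indeed, the viscous term equals $-\nu_k\int\nabla\Delta\varphi\cdot\nabla\zeta_k$, which tends to zero.

Since $\varphi_x$ need not vanish at the outlet, we add a corrector. With $r=L-x$ and $\alpha(y)=U(L,y)$, let

$$\varphi^c=\nu\,\chi(r/r_0)\,\frac{\varphi_x(L,y)}{\alpha(y)}\big(1-e^{-\alpha(y)r/\nu}\big).$$

Here $r_0$ is fixed so small that the support avoids $\Gamma$ and the curves $y=h_i$. On that support $\alpha\ge c$, and $\mathbf U$ is bounded with all derivatives. Then $\varphi+\varphi^c\in\mathcal V_{E_k}$ for large $k$, and

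$$|\partial_x^i\partial_y^j\varphi^c|\le C\nu+C\nu^{1-i}e^{-cr/\nu}.$$

In particular, $\|\varphi^c\|_\nu\le C$.

The only terms of $\mathcal L$ with more than two $x$-derivatives are $\nu\partial_x^4-U\partial_x^3$. The operator $\nu\partial_x^4-\alpha\partial_x^3$ annihilates $e^{-\alpha r/\nu}$, and $|U-\alpha|\le Cr$. Therefore $|\mathcal L\varphi^c|\le C\nu+C\nu^{-1}e^{-cr/\nu}$. Hardy's inequality at the outlet gives

$$|B(\varphi^c,\zeta_k)|\le C\|r\mathcal L\varphi^c\|\,\|\nabla\zeta_k\|\le C\sqrt{\nu_k}.$$

Since $|B(\varphi+\varphi^c,\zeta_k)|\le CN_{E_k}(\zeta_k)\to0$, the claim follows.

In the general case the claim extends to any inlet value $g=\varphi_x|_\Gamma\in C_c^\infty(\Gamma)$. Apply it to $\varphi+\Lambda(g_j-g)$ and let $g_j\to g$ in $H^2$.

**Step 3: test functions that reach the curves $y=h_i$.** Let $z$ be the vertical distance to these curves. For $\varphi\in\mathcal T$ put $\varphi_\eta=\chi(z/\eta)\varphi$.

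In the coordinates $(x,z)$ we have $|\partial_x^i\partial_z^j\varphi_\eta|\le C\eta^{1-j}$. By tangency, $\mathbf u_e\cdot\nabla=u_e\partial_x+O(z)\partial_z$. Hence $|\mathbf u_e\cdot\nabla(\Delta-\mu)\varphi_\eta|\le C/\eta$. Integrating by parts,

$$|B_0(\varphi_\eta,\zeta)|\le\frac C\eta\int_{z\le2\eta}|\zeta|\le C\sqrt\eta\,\|\zeta/z\|\longrightarrow0\qquad(\eta\to0).$$

Apply Step 2 to $\varphi-\varphi_\eta$. In the nondegenerate case we obtain $B_0(\varphi,\zeta)=0$ for all $\varphi\in\mathcal T$ with $\varphi_x|_\Gamma=0$. So $\zeta=0$, contradicting Step 1. In the general case we obtain $B_0(\varphi,\zeta)=0$ for all $\varphi\in\mathcal T$.

**Step 4: Rayleigh positivity.** In the coordinates $(x,\hat y)$ the domain is a rectangle or a half-strip. Odd reflection and mollification show that $\mathcal T$ is dense in $H^2\cap H_0^1$.

By (2.1), the equation $(\Delta-\mu)\varphi=\mathbf u_e\cdot\nabla\zeta$ has a solution $\varphi\in H_0^1$. This solution lies in $H^2$. In the half-strip this follows by odd reflection. In the rectangle it is the $H^2$ regularity of the Dirichlet problem on convex domains, for divergence-form elliptic operators with Lipschitz coefficients [Gr, Theorem 3.2.1.2].

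Thus $\|\mathbf u_e\cdot\nabla\zeta\|^2=B_0(\varphi,\zeta)=0$. It follows that

$$\int u_e\zeta^2=-\int x\,\mathbf u_e\cdot\nabla(\zeta^2)=0,$$

again contradicting Step 1. ∎

**Lemma 9.** *Shear flows satisfying (E) are nondegenerate.*

*Proof.* Here $\Omega=(0,L)\times I$ and $\mathbf u_e=(u_e(y),0)$. The Dirichlet operator $A=-\partial_y^2+\mu(y)$ on $L^2(I)$ is self-adjoint. It is nonnegative by the one-dimensional form of the identity in (2.1).

Let $\zeta$ be as in the definition of nondegeneracy. Let $\Pi$ be the spectral projection of $A$ onto $[0,R]$, and put $Z(x)=\Pi(u_e\zeta(x,\cdot))$. Then $Z(0)=Z(L)=0$. Testing with products $f(x)e(y)$ and using density, we get

$$\int_0^L\langle Z',f''e-fAe\rangle\,dx=0$$

for all $e$ in the range of $\Pi$ and all smooth $f$ with $f(0)=f'(0)=f(L)=0$.

Since $A$ is bounded on that range, $Z$ is smooth, $Z'''=AZ'$, and $Z'(L)=0$. Pairing the equation with $xZ$ gives

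$$\tfrac32\int_0^L\|Z'\|_{L^2(I)}^2+\tfrac12\int_0^L\langle AZ,Z\rangle=0.$$

So $Z=0$ for every $R$, and hence $\zeta=0$. ∎

## 5. Proof of Theorems 1 and 2

Take $E$ from Proposition 8. In case (b), read $\Omega_H$ for $\Omega$.

**The linear problem.** For a distribution $f$ put

$$\|f\|_*=\sup\{\langle f,\zeta\rangle:\zeta\in C_c^\infty(\Omega),\ \|\zeta\|_X\le1\}.$$

In the Hilbert space $(\mathcal V_E,\|\cdot\|_\nu)$ write $B(\varphi,\zeta)=(\varphi,T\zeta)_\nu$. By (4.1), $\|\zeta\|_X\le C\|T\zeta\|_\nu$. So $T\zeta\mapsto\langle f,\zeta\rangle$ is a well-defined functional of norm at most $C\|f\|_*$. Let $Sf$ be its Riesz representative in the closure of the range of $T$. Then $S$ is linear, and

$$\mathcal LSf=f,\qquad\|Sf\|_\nu\le C\|f\|_*. \tag{5.1}$$

Suppose $E=\{0\}$. The map $\mathcal L:H^2_0\to H^{-2}$ is a compact perturbation of a coercive operator. That operator is $\nu\Delta^2$ in a bounded domain and $\nu\Delta^2-u_\infty\partial_x\Delta$ in the half-strip. So $\mathcal L$ is Fredholm of index zero. By (5.1) its range contains $L^2$, which is dense, so $\mathcal L$ is bijective. Since $\|\operatorname{curl}\mathbf F\|_*\le\|\mathbf F\|$, this proves unique solvability and (1.5).

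**The nonlinear problem.** We have

$$\mathcal N(\Psi+\varphi)=\mathcal N(\Psi)+\mathcal L\varphi-Q(\varphi,\varphi),\qquad Q(\varphi,\tilde\varphi)=\partial_i\partial_j\big((\nabla^\perp\varphi)_i\,\partial_j\tilde\varphi\big).$$

Let $\varphi\in\mathcal V_E$ with $\|\varphi\|_\nu\le1$, and put $\mathbf w=\nabla^\perp\varphi$. Then $\mathbf w$ vanishes on the walls, $\|\mathbf w\|\le1$, and $\|\mathbf w\|_{H^1}\le C/\delta$. The Gagliardo–Nirenberg inequalities give

$$\|\mathbf w\|_{L^4}^4\le C\|\mathbf w\|^2\|\mathbf w\|_{H^1}^2,\qquad\|\mathbf w\|_{L^6}^3\le C\|\mathbf w\|\|\mathbf w\|_{H^1}^2.$$

Since $1/U\le C(1+\delta/d)$, it follows that

$$\int\frac{|\mathbf w|^4}U\le C\|\mathbf w\|_{L^4}^4+C\delta\,\|\mathbf w/d\|\,\|\mathbf w\|_{L^6}^3\le C\delta^{-2}.$$

By Cauchy–Schwarz and $\|\sqrt U\nabla^2\zeta\|\le\delta^{-1}\|\zeta\|_X$,

$$\|Q(\varphi,\tilde\varphi)\|_*\le C\nu^{-1}\|\varphi\|_\nu\|\tilde\varphi\|_\nu.$$

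Also $\|\mathcal N(\Psi)\|_*\le C\delta^M$. Hence $\varphi\mapsto S\big(Q(\varphi,\varphi)-\mathcal N(\Psi)\big)$ is a contraction of the ball $\|\varphi\|_\nu\le c\nu$ in $\mathcal V_E$, for $c$ small. Its fixed point satisfies $\|\varphi\|_\nu\le C\delta^M$, and $\mathbf u^\nu=\nabla^\perp(\Psi+\varphi)$ solves (1.1).

If $E=\{0\}$, injectivity of $\mathcal L$ shows that every solution in this ball is a fixed point. This gives the uniqueness statement.

**Pointwise bounds.** Write $\varphi=\varphi^\circ+\Lambda g$ with $\varphi^\circ\in H_0^2$, so that $g^\nu=-g$. We have $\|\varphi\|_{H^2}\le C\delta^{M-1}$. By the trace theorem and $\dim E<\infty$, every norm of $g$ is $O(\delta^{M-1})$.

The equation reads

$$\nu\Delta^2\varphi=\partial_i\partial_jF_{ij}-\mathcal N(\Psi),\qquad F_{ij}=U_i\partial_j\varphi-\varphi\,\partial_jU_i+(\nabla^\perp\varphi)_i\partial_j\varphi.$$

By (A2) and Sobolev embedding, $\|F_{ij}\|_{L^p}\le C_p\delta^{M-2}$ for $2\le p<\infty$.

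We use the following Meyers-type estimate (see [BMMM]). On a bounded Lipschitz domain there is $p>2$ such that $\|f\|_{W^{2,p}}\le C\|\Delta^2f\|_{W^{-2,p}}$ for all $f\in H_0^2$ for which the right side is finite.

Apply it to $\varphi^\circ$. In the half-strip, first multiply by translates of a cutoff in $y$; the commutators are bounded in $H^{-1}\subset W^{-2,p}$ by $C\|\varphi^\circ\|_{H^2}$. We obtain $\|\varphi\|_{W^{2,p}}\le C\delta^{M-4}$, uniformly on subsets of unit height. Thus $\|\nabla\varphi\|_{L^\infty}\le C\delta^{M-4}$, and (1.3) follows from (A1).

Now $F_{ij}=O(\delta^{M-4})$ in $W^{1,p}$ on bounded sets. The local elliptic estimate at a smooth boundary gives $\|\varphi\|_{W^{3,p}}\le C\delta^{M-6}$ near any compact part of a wall away from the corners. There $\delta|\nabla^2\varphi|\le C\delta$, and (1.4) follows from (A1). With Lemma 9, this proves both theorems. ∎

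## 6. Construction of the approximate solution

The scheme is classical; compare [GI2, GZ1]. We give a proof because we need it at all orders, for arbitrary $L$ and curved walls.

### 6.1 Two lemmas in von Mises variables

The barriers below go back to Oleinik [OS]. Write $\xi_*=\min(\xi,1)$.

**Lemma 10.** *Let $u\asymp\sqrt{\xi_*}$ on $[s_0,s_1]\times I$, where $I=(0,\infty)$ or $I=(1/j,j)$. Let $Z$ be continuous on the closure, classically differentiable, and zero on the parabolic boundary. Suppose that $Z/\xi_*$ is bounded and*

$$|Z_s-uZ_{\xi\xi}|\le C_0|Z|/\xi_*+F.$$

*(i) If $F\le(1+\xi)^{-m}$ with $m\ge0$, then $|Z|\le C\xi_*(1+\xi)^{-m}$.*

*(ii) If $F\le1/\xi_*$, then $|Z|\le C$.*

*The constants depend neither on $j$ nor on the assumed bound for $Z/\xi_*$.*

*Proof.* Choose smooth positive functions $p_1,p_2,p_3$ on $(0,\infty)$. Near $0$ let them equal $\xi-\xi^{4/3}$, $\xi^{1/2}$, $\xi^{1/2}$ respectively, and near $\infty$ let them equal $\xi^{-m}$, $1$, $\xi$.

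Near $0$ we have $-up_1''\asymp\xi^{-1/6}$ and $-up_i''\asymp\xi^{-1}$ for $i=2,3$. These dominate $C_0p_i/\xi$. So for large $\lambda$, the functions $\bar p_i=e^{\lambda(s-s_0)}p_i$ satisfy

$$(\partial_s-u\partial_\xi^2-C_0/\xi_*)\bar p_i\ \ge\ c(1+\xi)^{-m},\quad c/\xi_*,\quad c\qquad\text{for }i=1,2,3\text{ respectively}.$$

Take $i=1$ in case (i) and $i=2$ in case (ii). Suppose $(\pm Z-\bar p_i/c)/\bar p_3$ has a positive supremum $\vartheta$. Since $Z/\bar p_3\to0$ at the ends of $I$, the supremum is attained off the parabolic boundary. At that point $\bar p_i/c+\vartheta\bar p_3$ touches $\pm Z$ from above. Hence $\pm(Z_s-uZ_{\xi\xi})>C_0|Z|/\xi_*+F$ there, a contradiction. ∎

If $Z=\xi\,G(s,t)$ with $t=\sqrt\xi$, then

$$4tZ_{\xi\xi}=tG_{tt}+3G_t. \tag{6.1}$$

**Lemma 11.** *Let $G$ be smooth for $0<t\le1$, with every $\partial_s^kG$ bounded. Suppose $tG_{tt}+3G_t=R(s,t,G,G_s)$, where $R$ is smooth on the closure of the range of its arguments. Then $G$ is smooth up to $t=0$.*

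*Proof.* Write $\tilde R(s,t)$ for the right side, so that $(t^3G_t)_t=t^2\tilde R$. Then $t^3G_t$ has a limit at $t=0$, and the limit is zero because $G$ is bounded. Thus

$$G_t(s,t)=\int_0^1\vartheta^2\tilde R(s,\vartheta t)\,d\vartheta.$$

If $\partial_s^k\partial_t^jG$ is bounded for all $k$ and all $j\le l$, the same holds for $\tilde R$. The formula then gives the bounds for $j=l+1$. ∎

### 6.2 The linear problems

The linearized Prandtl operator, acting on stream functions, is

$$\mathcal P\theta=u\theta_{sY}+u_s\theta_Y+v\theta_{YY}-u_Y\theta_s-\theta_{YYY}.$$

**Lemma 12.** *Let $u$ be an attached solution on $[0,\ell]$. For $F\in\mathcal S$ and $g\in C^\infty[0,\ell]$ there is a smooth $\theta$ with $\mathcal P\theta=F$, $\theta(s,0)=0$, $\theta_Y(s,0)=g$ and $\theta_Y\in\mathcal S$.*

*Proof.* Subtracting $gYe^{-Y}$, we may assume $g=0$. Use the variables $(s,\xi)$ with $\xi=\int_0^Yu$. The derivative in $s$ at fixed $\xi$ is $D=\partial_s+(v/u)\partial_Y$, and $\partial_\xi=u^{-1}\partial_Y$. For $Z=u\theta_Y-u_Y\theta$ and $\kappa=u_{YY}/u^2$, a direct computation gives

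$$DZ-uZ_{\xi\xi}-\kappa Z=\mathcal P\theta+\frac\theta u\,(u_{YYY}-uu_{sY}-vu_{YY}).$$

The last bracket vanishes by (1.2). So it suffices to solve

$$DZ-uZ_{\xi\xi}-\kappa Z=F \tag{6.2}$$

with $Z/u^2\in\mathcal S$, and then set $\theta=u\int_0^YZ/u^2$.

Extend $q,u,F$ smoothly to $s\in[-\eta,\ell]$, keeping $u(s,0)=0$ and the positivity and decay conditions, with $F=0$ near $s=-\eta$. Put $v=-\int_0^Yu_s$. The extension need not solve (1.2).

The field $D$ is smooth, is tangent to $Y=0$, and has coefficients of polynomial growth. Hence for all $k,m$,

$$|D^ku|\le Cu,\qquad|D^k\kappa|\le C/\xi_*,\qquad|D^kF|\le C(1+\xi)^{-m}.$$

Solve the uniformly parabolic problem (6.2) on $1/j<\xi<j$ with zero data. Its solution is smooth on the closed rectangle. Divide (6.2) by $u$, apply $D^k$, and multiply by $u$. For $Z_k=D^kZ$ this gives

$$|DZ_k-u\partial_\xi^2Z_k|\le\frac C{\xi_*}\sum_{i\le k}|Z_i|+C(1+\xi)^{-m}.$$

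By Lemma 10(i) and induction, $|Z_k|\le C_{k,m}\xi_*(1+\xi)^{-m}$, uniformly in $j$.

Interior parabolic estimates allow us to let $j\to\infty$. They also give rapid decay of all derivatives for $\xi\ge1$. Near the wall, $t=\sqrt\xi$ is a smooth coordinate, and $t/u$ and $t^2\kappa$ are smooth. By (6.1), $G=Z/\xi$ satisfies

$$tG_{tt}+3G_t=4(t/u)(t^2G_s-t^2\kappa G-F).$$

Lemma 11 shows that $G$ is smooth up to the wall. Hence $Z/u^2\in\mathcal S$. ∎

**Lemma 13.** *For $f\in\mathcal S$ there is $\psi\in\mathcal S$ with $\mathbf u_e\cdot\nabla(\Delta-\mu)\psi=f$ in $\Omega$ and with prescribed smooth values on the curves $y=h_i$.*

*Proof.* Subtracting a smooth lift, we may take the boundary values to be zero. The streamlines are graphs over $[0,L]$ with bounded slope. Integrating along them gives $g\in\mathcal S$ with $\mathbf u_e\cdot\nabla g=f$.

Extend $h_i$, $g$ and $u_e>0$ to a slightly longer interval in $x$, and put $\mu=\Delta u_e/u_e$ there. Estimate (2.1) still holds, so $(\Delta-\mu)\psi=g$ has an $H_0^1$ solution in the longer domain. It is smooth on $\overline\Omega$, which avoids the new corners.

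In the half-strip, test the equation with $\omega^2\psi$, where $\omega=(R+\min(y,T))^m$. Since $|\nabla\omega|\le m\omega/R$, (2.1) gives $\|\omega\psi\|_{H^1}\le C\|\omega g\|$ for large $R$. Let $T\to\infty$ and use local elliptic estimates. ∎

### 6.3 Proof of Proposition 4

We describe the lower wall. An upper wall is treated at the same time by the reflection $y\mapsto-y$, $\psi\mapsto-\psi$. On an artificial boundary we take $\psi_k=0$ for $k\ge1$.

**The hierarchy.** We seek a formal solution

$$\sum_{k\ge0}\delta^k\psi_k(x,y)+\delta\sum_{k\ge0}\delta^k\beta_k(s,Y),\qquad Y=n/\delta,\quad\beta_k\in\mathcal S.$$

The outer series solves $\mathcal N=0$ formally if, for $k\ge1$,

$$\mathbf u_e\cdot\nabla(\Delta-\mu)\psi_k=f_k, \tag{6.3}$$

where $f_k\in\mathcal S$ is determined by $\psi_0,\dots,\psi_{k-1}$.

The map $(x,y)\mapsto(s,n)$ has Jacobian $1$, and

$$\delta\partial_y=\frac1\gamma\partial_Y,\qquad\delta\partial_x=-\frac{h'}\gamma\partial_Y+\delta\Big(\gamma\partial_s-\frac{\gamma'}\gamma Y\partial_Y\Big).$$

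Hence $\Delta_\delta:=\delta^2\Delta=\partial_Y^2+\delta\Delta_1+\delta^2\Delta_2$, with coefficients smooth in $s$ and polynomial in $Y$. It follows that

$$\mathcal N(\delta\Phi)=-\delta^{-1}\mathcal N_\delta(\Phi),\qquad\mathcal N_\delta(\Phi)=(\Phi_Y\partial_s-\Phi_s\partial_Y)\Delta_\delta\Phi-\Delta_\delta^2\Phi.$$

By (1.2), $\mathcal N_0$ vanishes at $\int_0^Yu$. Its linearization there is $\partial_Y\mathcal P$.

Up to a constant, the Taylor expansion of the outer series at the wall is $\delta P$, where

$$P=\sum_{k\ge0}\delta^kP_k,\qquad P_k=\sum_{j=0}^{k+1}\frac{Y^j}{j!}\,\partial_n^j\psi_{k+1-j}(s,0).$$

Let $a_k(s)$ be the wall value of $\psi_k$, and put $\theta_k=\beta_k+a_{k+1}$ and $\beta=\sum\delta^k\beta_k$. We require $\mathcal N_\delta(P+\beta)-\mathcal N_\delta(P)=0$ order by order.

Order zero holds with $\theta_0=\int_0^Y(u-q)$. At order $k\ge1$, every term contains a derivative of some $\beta_j$ as a factor. The unknown $\psi_{k+1}$ enters only through $-a_{k+1}'u_{YY}=\partial_Y\mathcal Pa_{k+1}$. So the equation is

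$$\partial_Y\mathcal P\theta_k=R_k,$$

where $R_k\in\mathcal S$ is determined by $\psi_0,\dots,\psi_k$ and $\beta_0,\dots,\beta_{k-1}$. By Lemma 12 we solve

$$\mathcal P\theta_k=-\int_Y^\infty R_k,\qquad\theta_k(s,0)=0,\qquad\partial_Y\theta_k(s,0)=-\partial_n\psi_k(s,0). \tag{6.4}$$

These boundary conditions also hold for $k=0$.

Given $\theta_k$, set $a_{k+1}=\theta_k(s,\infty)$ and $\beta_k=\theta_k-a_{k+1}\in\mathcal S$. Then solve (6.3) for $\psi_{k+1}$ with wall value $a_{k+1}$, using Lemma 13. This closes the induction.

**Truncation.** With $n_0$ small and fixed, define

$$\Psi^o=\sum_{k=0}^M\delta^k\psi_k+\delta^{M+1}\chi(n/n_0)a_{M+1}(s),\qquad\Psi=\Psi^o+\delta\chi(n/n_0)\sum_{k=0}^M\delta^k\beta_k(s,n/\delta).$$

By (6.4), $\Psi$ is constant on the wall and $\Psi_n=0$ there. By (6.3), $\|\mathcal N(\Psi^o)\|\le C\delta^{M+1}$.

For $n\le n_0$, Taylor's formula gives, with all $(s,Y)$-derivatives,

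$$\delta^{-1}(\Psi^o-\mathrm{const})=\sum_{k\le M}\delta^kP_k+O\big(\delta^{M+1}(1+Y)^{M+2}\big).$$

In $\mathcal N(\Psi)-\mathcal N(\Psi^o)$ every term has a rapidly decreasing factor, and the inner orders $0,\dots,M$ cancel. This difference is therefore $O(\delta^M)$. For $n\ge n_0$ the layer terms are smaller than any power of $\delta$. This proves the residual bound.

Since $\nabla^\perp n=\mathbf t+O(n)$ and $\partial_Y\beta_0=u-q$, the rest of (A1) follows from the formula for $\Psi$. So does (A4).

**Bounds near the wall.** The function $\Psi_n-u(s,n/\delta)$ vanishes at $n=0$ and has a uniformly bounded $n$-derivative, so it is $O(n)$. By (P), $u(s,n/\delta)\ge c\,\omega$, where $\omega=n/(n+\delta)$. Hence $\gamma U=\Psi_n\ge c\omega/2$ on a fixed strip $n\le n_1$. Outside the wall strips, $U\ge c$ by (A4).

Let $\Sigma$ be the algebra of $\delta$-dependent functions on this strip satisfying $|\partial_s^j\partial_n^kf|\le C_{jk}(n+\delta)^{-k}$ for all $j,k$. It contains $\Psi_n$ and $\Psi_s$, which completes (A2).

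The average $\mathcal Af(s,n)=\int_0^1f(s,\vartheta n)\,d\vartheta$ preserves $\Sigma$. If $f\in\Sigma$ vanishes at $n=0$, then $f/\omega=f+\mathcal A(\delta f_n)\in\Sigma$. Apply this to $\Psi_n$ and to $\Psi_s/n=\mathcal A\Psi_{sn}$. Since $\Psi_n/\omega\ge c$, we get $\Psi_s/\Psi_n\in n\Sigma$. The identity

$$V/U=h'+\gamma'n-\gamma^2\Psi_s/\Psi_n$$

then gives the bounds in (A3). Finally, $\mathbf b\to\mathbf b_e$ uniformly, by the uniform Lipschitz bound and (A4). ∎

## 7. Proof of Corollary 3

We first show that $u$ satisfies (P) on compact subintervals of $(0,s_*)$. For favourable pressure, smoothness up to the wall is due to Wang and Zhang [WZ]. All estimates below are locally uniform in $s\in(0,s_*)$.

**Interior bounds.** In the variables $(s,\xi)$, the function $w=u^2$ satisfies

$$w_s=u\,w_{\xi\xi}+f,\qquad f=(q^2)',\qquad w\asymp\xi_*.$$

Both $w_\xi=2u_Y$ and $w_s=2u_{YY}+f$ are bounded. For $r\le1$ consider $r^{-1}w(s'+r^{3/2}\hat s,\,r\hat\xi)$ near $(\hat s,\hat\xi)=(0,1)$. It is comparable to $1$, is uniformly Lipschitz, and solves a uniformly parabolic equation.

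Schauder estimates therefore show that $w$ is smooth for $\xi>0$, and that $Z_j=\partial_s^jw$ satisfies

$$|Z_j|\le C_j\xi_*^{1-3j/2}. \tag{7.1}$$

Without rescaling, they bound all derivatives of $w$ for $\xi\ge1$.

**Tangential derivatives.** We claim that $|Z_k|\le C\xi_*$ for all $k$. This holds for $k=0$. Assume it up to order $k$. Interpolating in $s$ between this bound and (7.1), with $j=3k+2$, gives

$$\sup_s|Z_{k+1}|\le C\sup_s|Z_k|^{1-1/j}\sup_s|Z_{k+j}|^{1/j}+C\sup_s|Z_k|\le C/\xi_*. \tag{7.2}$$

Differentiate $(w_s-f)/\sqrt w=w_{\xi\xi}$ in $s$, $k$ times, and multiply by $u$. We get

$$Z_{k+1}-u\,\partial_\xi^2Z_k=\tilde R_k,$$

where $\tilde R_k$ is a polynomial in $f$, its derivatives, and the bounded quantities $Z_i$ and $Z_i/w$ for $1\le i\le k$.

Let $D_h$ be the forward difference quotient in $s$, and put $Z=D_hZ_k$. Then

$$Z_s-uZ_{\xi\xi}=D_h\tilde R_k+(D_hu)\,\Big(\frac{Z_{k+1}-\tilde R_k}{u}\Big)(s+h,\xi).$$

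The induction hypothesis gives $|D_h\tilde R_k|\le C(1+|Z|/\xi_*)$. For $k=0$ the last term is $O(|Z|/\xi_*)$, because $w_s$ is bounded. For $k\ge1$ it is $O(1+\sup_s|Z_{k+1}|)$, because $|D_hu|\le Cu$.

Multiply $Z$ by a cutoff in $s$ that vanishes near the left end of the interval. The product $\tilde Z$ satisfies

$$|\tilde Z_s-u\tilde Z_{\xi\xi}|\le C|\tilde Z|/\xi_*+C\big(1+\sup_s|Z_{k+1}|\big),$$

and $\tilde Z/\xi_*$ is bounded for each fixed $h$. By (7.2) and Lemma 10(ii), $\tilde Z$ is bounded uniformly in $h$. So $Z_{k+1}$ is bounded on every compact subinterval. Lemma 10(i) with $m=0$ then gives $|Z_{k+1}|\le C\xi_*$, which proves the claim.

**Smoothness at the wall.** By (6.1), $G=w/\xi\asymp1$ solves

$$tG_{tt}+3G_t=4(t^2G_s-f)/\sqrt G.$$

By Lemma 11, $G$ is smooth up to $t=0$. Since $Y=\int_0^t2G^{-1/2}\,dt$ and $u=t\sqrt G$, the function $u$ is smooth in $(s,Y)$ up to the wall, and $u_Y(s,0)>0$.

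**Decay.** The bounded function $w-q^2$ solves $Z_s=uZ_{\xi\xi}$ and is $O(\xi^{-m})$ at $s=0$. Comparison with $Ce^{\lambda s}\xi^{-m}$ on $\xi\ge1$, followed by interior estimates, shows that it decays rapidly with all derivatives. For $\xi\ge1$, the change of variables $Y=\int_0^\xi w^{-1/2}$ has $Y_\xi\asymp1$ and derivatives of polynomial growth. Hence $u-q\in\mathcal S$, and (P) holds over $[a,b]$.

**Conclusion.** Normalize $\psi_0=0$ on the wall. Since $\partial_y\psi_0=q/\gamma>0$ there, a thin stream tube $\{a<x<b,\ 0<\psi_0<\eta\}$ is a channel satisfying (E), with an artificial upper boundary. Theorem 2(b) applies to it. ∎

## References

[BMMM] K. Brewster, D. Mitrea, I. Mitrea, M. Mitrea, *Extending Sobolev functions with partially vanishing traces from locally $(\varepsilon,\delta)$-domains and applications to mixed boundary problems*, J. Funct. Anal. 266 (2014).

[CWZ] Q. Chen, D. Wu, Z. Zhang, *On the stability of shear flows of Prandtl type for the steady Navier–Stokes equations*, Sci. China Math. 66 (2023).

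[DGIM] K. G. Duong, T.-E. Ghoul, S. Iyer, Y. Maekawa, *Boundary-layer separation beyond the square-root law*, arXiv:2610.01689.

[DM] A.-L. Dalibard, N. Masmoudi, *Separation for the stationary Prandtl equation*, Publ. Math. IHÉS 130 (2019).

[GI1] Y. Guo, S. Iyer, *Validity of steady Prandtl layer expansions*, arXiv:1805.05891.

[GI2] Y. Guo, S. Iyer, *Regularity and expansion for steady Prandtl equations*, arXiv:1903.08086.

[GI3] Y. Guo, S. Iyer, *Steady Prandtl layer expansions with external forcing*, Quart. Appl. Math. 81 (2023).

[GLMZ] Y. Guo, H. Li, X. Ma, M. Zhang, *Validity of three-dimensional axisymmetric steady Prandtl expansion*, arXiv:2611.02492.

[GM] D. Gérard-Varet, Y. Maekawa, *Sobolev stability of Prandtl expansions for the steady Navier–Stokes equations*, Arch. Ration. Mech. Anal. 233 (2019).

[GN] Y. Guo, T. Nguyen, *Prandtl boundary layer expansions of steady Navier–Stokes flows over a moving plate*, arXiv:1411.6984.

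[Gr] P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.

[GX] C. Gao, Z. Xin, *Prandtl boundary layers in an infinitely long convergent channel*, arXiv:2308.03440.

[GZ1] C. Gao, L. Zhang, *On the steady Prandtl boundary layer expansions*, arXiv:2001.10700.

[GZ2] C. Gao, L. Zhang, *Remarks on the steady Prandtl boundary layer expansions*, arXiv:2107.08372.

[IM] S. Iyer, N. Masmoudi, *Global inviscid limit of 2D, stationary Navier–Stokes and stability of Prandtl expansions* (2026); see also the companion paper arXiv:2103.09170.

[IZ] S. Iyer, C. Zhou, *Stationary inviscid limit to shear flows*, arXiv preprint, November 2017.

[JT] Z. Jia, T. Tao, *Prandtl–Batchelor flow in a periodic channel with counter-moving walls*, arXiv:2611.34443.

[OS] O. A. Oleinik, V. N. Samokhin, *Mathematical Models in Boundary Layer Theory*, Chapman & Hall/CRC, 1999.

[SWZ] W. Shen, Y. Wang, Z. Zhang, *Boundary layer separation and local behavior for the steady Prandtl equation*, Adv. Math. 389 (2021).

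[WZ] Y. Wang, Z. Zhang, *Global $C^\infty$ regularity of the steady Prandtl equation*, arXiv:1912.08402.
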